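\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Two-sided bounds for magnetic Schr\"odinger operators]{Two-sided eigenvalue bounds for two-dimensional magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

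\begin{abstract}
We estimate from above and below, with absolute constants, the number of negative eigenvalues of a planar magnetic Schr\"odinger operator with an arbitrary vector potential in $L^2_{loc}$ and an arbitrary attractive potential in $L^1_{loc}$. We show that the field can be replaced by an explicit scalar potential, which is also an optimal Hardy weight. This yields Cwikel--Lieb--Rozenblum type bounds for every non-zero field. For decaying fields we find the best bound that is linear in the potential, and hence a necessary and sufficient condition for semiclassical growth.
\end{abstract}

\maketitle

\section{\bf Introduction}

A spinless charged particle in the plane, subject to a magnetic field $B=\curl A$ and an electric potential $-V\le 0$, is described by the operator
$$
H_B-V,\qquad H_B=(i\nabla+A)^2\quad\text{in } L^2(\R^2).
$$
This paper concerns the number $N(H_B-V)$ of its negative eigenvalues. In dimension $d\ge3$ the Cwikel--Lieb--Rozenblum inequality bounds the corresponding number by $C_d\int V^{d/2}$. For $d=2$ and $B=0$ there are two obstructions to such a bound. Arbitrarily weak potentials bind, and for some $V\in L^1$ the number $N(-\Delta-\lambda V)$ grows faster than $\lambda$ \cite{bl}. The known substitutes involve logarithmic weights and Orlicz norms \cite{sol,ls,sh}.

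A non-zero field generates a Hardy inequality \cite{lw,we}, which removes the first obstruction. From this Kova\v{r}\'{\i}k \cite[Thms.~3.1, 3.4]{ko} deduced that, for all $a>0$,
\begin{align}
N(H_B-V)&\le C_{B,a}\int V\big((1+|\log|x||)^{1+a}+\log(1+V)\big)\,dx, \label{k1}\\
N(H_B-V)&\le C_{B,a}\int V^{1+a}(1+|x|)^{2a}\,dx. \label{k2}
\end{align}
The first bound holds for every $B\neq0$, the second under a condition from \cite{lw} that keeps the flux away from the integers. Neither is linear in $V$. Linear bounds were proved in \cite{ko} for radial fields. Baur and Kova\v{r}\'{\i}k \cite{bk} extended them to non-radial decaying fields of non-zero total flux, and left the case of zero flux open. Bounds with super-linear growth are given in \cite{kr}, and the Aharonov--Bohm field is treated in \cite{bel,flr}. All these are upper bounds. Two-sided estimates have been obtained under regularity or structural conditions on the field, see \cite{shen,po}.

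In the first part of the paper we prove two-sided estimates with no condition on $B$ or $V$. Theorem \ref{main} replaces the field by a scalar potential $W_B$, and Theorem \ref{cond} expresses $N(H_B-V)$ as a packing number. Theorem \ref{clr} is an integral bound with an absolute constant. It contains \eqref{k1} with $a=0$ and a logarithmic endpoint of \eqref{k2}.

In the second part we study bounds that are homogeneous in $V$. Theorem \ref{sharp} gives such a bound for every $B\ne0$, and shows that for decaying fields it is the best possible up to a constant. In particular it settles the question left open in \cite{bk}.

\section{\bf Preliminaries and notation}

Throughout, $A\in L^2_{loc}(\R^2;\R^2)$, $B=\curl A$ in the sense of distributions, and $0\le V\in L^1_{loc}(\R^2)$. Put $D=\nabla-iA$ and, for $0\le U\in L^1_{loc}$,
$$
h[u]=\int|Du|^2,\qquad E_U[f]=\int\big(|\nabla f|^2+U|f|^2\big),\qquad \|u\|_V^2=\int V|u|^2 .
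$$
We define $N(H_B-V)$ as the supremum of the dimensions of the subspaces of $C_0^\infty(\R^2)$ on which $h[u]-\|u\|_V^2$ is negative definite, and $N(-\Delta+U-V)$ likewise. For a semibounded closable form this is the dimension of the negative spectral subspace. By mollification, $C_0^\infty$ may be replaced by the space $X$ of bounded, compactly supported functions in $H^1(\R^2)$. Since $e^{i\phi}X=X$ for real $\phi\in H^1_{loc}$, these numbers do not depend on the gauge. We use the diamagnetic inequality $|\nabla|u||\le|Du|$ for scalar and vector-valued $u$.

The letters $C,c$ denote positive absolute constants, and subscripts indicate any dependence. We write $\simeq$ for two-sided estimates.

The letters $P,Q,S$ denote half-open dyadic squares. The side of $Q$ is $\ell_Q$, its concentric dilates are $2Q$ and $3Q$, and $\av{f}_Q$ is the mean of $f$ over $Q$. For $f\in X$ and a.e.\ $x\in Q$ we have the standard estimate
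\begin{equation}\label{max}
|f(x)-\av f_Q|+\av{|f-\av f_Q|}_Q\le C\ell_Q\,\mathsf M|\nabla f|(x),
\end{equation}
where $\mathsf M$ is the Hardy--Littlewood maximal operator. The truncations $\theta_k(s)=\min\{1,(2^{1-k}s-1)_+\}$, $k\in\Z$, equal $1$ for $s\ge 2^k$ and satisfy
\begin{equation}\label{trunc}
\sum_k4^k\theta_k'(s)^2\le 4,\qquad \sum_k4^k\theta_k(s)^2\le 6s^2\qquad\text{for a.e. } s>0 .
\end{equation}

Let $\F$ be the tiling of $\R^2$ by the four unit squares forming $[-1,1)^2$ and, for each $n\ge0$, the twelve squares of side $2^n$ forming $[-2^{n+1},2^{n+1})^2\setminus[-2^n,2^n)^2$. The squares $2F$, $F\in\F$, have bounded overlap, and $1+|x|\simeq\ell_F$ on $2F$.

The field enters our results through its local Neumann ground state energies. We set
\begin{equation}\label{defW}
\beta_Q=\min\bigg\{1,\ |Q|\inf_{u\in X}\frac{\int_{3Q}|Du|^2}{\int_{3Q}|u|^2}\bigg\},\qquad
W_B(x)=\sum_{Q\ni x}\frac{\beta_Q^2}{|Q|}.
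\end{equation}

\section{\bf Main results}

\subsection{Eigenvalue bounds for general magnetic fields}

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $A$ and $V$, we have $W_B\in L^1_{loc}$, $H_B\ge W_B/C$ and
\begin{equation}\label{eq-main}
\tfrac12\,N(-\Delta+W_B-V/C)\ \le\ N(H_B-V)\ \le\ 2\,N(-\Delta+W_B-CV).
\end{equation}
Moreover, $N(H_B-V)\le 2N(-\Delta-4V)$.
\end{theorem}

The operator can be removed from the estimate altogether. For $K$ compact in an open set $\Omega$, let $\capa_B(K,\Omega)$ be the infimum of $E_{W_B}[f]$ over Lipschitz functions $f$ with compact support in $\Omega$ and $f=1$ on $K$. Let $\mathcal C_B(V)$ be the supremum of the numbers $n$ for which there are disjoint open sets $\Omega_1,\dots,\Omega_n$ and compact sets $K_j\subset\Omega_j$ with $\int_{K_j}V>\capa_B(K_j,\Omega_j)$.

\begin{theorem}\label{cond}
There is an absolute constant $C$ such that, for all $A$ and $V$,
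$$
\tfrac12\,\mathcal C_B(V/C)\ \le\ N(H_B-V)\ \le\ C\,\mathcal C_B(CV).
$$
\end{theorem}

For the integral bound, let $b_Q\in[0,1]$ be any numbers such that $b_Q\av{|u|^2}_Q\le h[u]$ for all $u\in X$. The choice $b_Q=\beta_Q$ is always admissible. Put
$$
G(x,v)=\inf_Q\Big\{\frac1{b_Q}+\log\Big(1+\frac{\dist(x,Q)}{\ell_Q}\Big)+\log(1+v|Q|)\Big\}.
$$

\begin{theorem}\label{clr}
With an absolute constant $C$,
$$
N(H_B-V)\le C\int_{\R^2}V(x)\,G(x,V(x))\,dx .
$$
\end{theorem}

Under the hypothesis of \eqref{k2}, and in particular for regular fields of finite non-integer flux, it is known \cite{lw,ko} that
\begin{equation}\label{lwh}
H_B\ge c_B(1+|x|^2)^{-1}.
\end{equation}

\begin{corollary}\label{end}
If $B\ne0$, then
\begin{equation}\label{e1}
N(H_B-V)\le C_B\int V\big(\log(2+|x|)+\log(1+V)\big)\,dx .
\end{equation}
If \eqref{lwh} holds, then
\begin{equation}\label{e2}
N(H_B-V)\le C_B\int_{\{(1+|x|^2)V>c_B/2\}}V\log\big(1+(1+|x|^2)V\big)\,dx .
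\end{equation}
\end{corollary}

These two bounds imply \eqref{k1} and \eqref{k2} for every $a>0$.

\subsection{Eigenvalue bounds with the correct strong coupling behavior}

A \emph{frame} is a set $R=Q\setminus Q'$, where $Q$ lies in a member of $\F$ and $Q'$ is either empty or a dyadic square properly contained in $Q$. Put
$$
\tau(R)=\Big(\int_RV\Big)^{-1}\iint_{R\times R}V(x)V(y)\log\frac{2\ell_Q}{|x-y|}\,dx\,dy,
$$
with $\tau(R)=0$ if $\int_RV=0$. Let $n_V(t)$ be the supremum of the cardinalities of families of disjoint frames with $\tau>t$. For $n\ge1$ let $\zeta_n=2^n\int_{\{2^{n-1}\le\log|x|<2^n\}}V$. For $\sigma\ge1$ define
$$
[V]_\sigma=\sup_{t>0}t^\sigma n_V(t),\qquad \{V\}_\sigma=\sup_{t>0}t^\sigma\,\#\{n:\zeta_n>t\}.
$$
Both functionals are homogeneous of degree $\sigma$. We compare them with
$$
M_\sigma(H_B)=\sup_{\lambda>0}\lambda^{-\sigma}N(H_B-\lambda V),
$$
which, as a functional of $V$, is the smallest upper bound on $N(H_B-V)$ with this homogeneity.

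\begin{assumption}\label{ass}
$0\ne B\in L^p_{loc}(\R^2)$ for some $p>1$, and $B(x)=O(|x|^{-2-\delta})$ at infinity for some $\delta>0$. We write $\Phi=\frac1{2\pi}\int B$.
\end{assumption}

\begin{theorem}\label{sharp}
Let $\sigma\ge1$. The constants below depend only on $B$ and $\sigma$.
\begin{enumerate}
\item[(i)] If $B\neq0$, then $M_\sigma(H_B)\le C_{B,\sigma}([V]_\sigma+\{V\}_\sigma)$.
\item[(ii)] If \eqref{lwh} holds, then $M_\sigma(H_B)\le C_{B,\sigma}[V]_\sigma$.
\item[(iii)] Under Assumption \ref{ass},
$$
M_\sigma(H_B)\simeq\begin{cases}[V]_\sigma&\text{if }\Phi\notin\Z,\\ [V]_\sigma+\{V\}_\sigma&\text{if }\Phi\in\Z.\end{cases}
$$
\end{enumerate}
\end{theorem}

For $\sigma=1$, part (iii) characterizes the potentials, radial or not, for which $N(H_B-\lambda V)\le\mathrm{const}\cdot\lambda$ for all $\lambda>0$. The following consequence is easier to check.

\begin{corollary}\label{orl}
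If $B\ne0$, then
$$
N(H_B-V)\le C_B\bigg(\sum_{F\in\F}\int_FV\log\Big(e+\frac{V}{\av V_F}\Big)dx+\int_{|x|>1}V\log|x|\,dx\bigg).
$$
If \eqref{lwh} holds, the last integral can be omitted.
\end{corollary}

\section{\bf Discussion}

\begin{remark}[\bf Hardy weights]
Apply \eqref{eq-main} when one of its terms vanishes. It shows that $H_B\ge\rho\ge0$ implies $-\Delta+W_B\ge\rho/C$, and that $-\Delta+W_B\ge\rho\ge0$ implies $H_B\ge\rho/C$. In this sense $W_B$ is an optimal Hardy weight for every field.
\end{remark}

\begin{remark}[\bf Earlier linear bounds]
Baur and Kova\v{r}\'{\i}k \cite[Cor.~1.3]{bk} proved, for decaying fields with $\Phi\in\Z\setminus\{0\}$ and for $p>1$, that
\begin{equation}\label{bkb}
N(H_B-V)\le C_{B,p}\Big(\int_0^\infty\|V(r,\cdot)\|_{L^p(\mathbb S^1)}\,r\,dr+\|V\log|x|\|_{L^1(\R^2)}\Big).
\end{equation}
They asked whether this holds for $\Phi=0$ \cite[Rem.~1.8]{bk}. Applying \eqref{bkb} and Theorem \ref{sharp}(iii) to one smooth compactly supported field of flux $1$, we see that the right side of \eqref{bkb} dominates $[V]_1+\{V\}_1$. By Theorem \ref{sharp}(i), inequality \eqref{bkb} therefore holds for \emph{every} non-zero field. Our bound is strictly stronger. If $V$ equals $|x-x_0|^{-2}|\log|x-x_0||^{-3}$ near some $x_0\ne0$ and vanishes elsewhere, then Corollary \ref{orl} applies, while the right side of \eqref{bkb} is infinite for all $p>1$.
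\end{remark}

\begin{remark}[\bf Methods]
Semigroup domination \cite{ro,fr} transfers power-type upper bounds from $-\Delta+U$ to $H_B+U$, but it gives no lower bounds. We compare the operators by algebraic constructions instead. One of them, the map $u\mapsto u\otimes\bar u/|u|$, is a continuous version of a device used for graph spectra in \cite{bhsv}. The proof of Theorem \ref{cond} follows the scheme of \cite{lot} for planar graphs. The splitting in the proof of Theorem \ref{clr} is modelled on \cite{hkrv}. Local magnetic Neumann energies were used in \cite{kms}. The truncation method is Maz'ya's \cite{ma}, and tree models of planar capacity appear in \cite{ars}. The quantity $\tau$ is a planar version of the testing quantity of \cite{ks}, and the numbers $\zeta_n$ and their treatment go back to \cite{sol,bl}.
\end{remark}

\begin{remark}
We make no claim about sharp constants. The lower bounds in terms of frames are proved only under Assumption \ref{ass}, and they concern the supremum over $\lambda$. For general fields, or at a fixed coupling, the two-sided results are Theorems \ref{main} and \ref{cond}.
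\end{remark}

\section{\bf Proofs of the main results: general fields}

\begin{lemma}\label{bessel}
Let $(T,q)$ be $(H_B,h)$ or $(-\Delta+U,E_U)$. Let $u_1,\dots,u_k$ be orthonormal in $L^2(Vdx)$, and let $\psi_1,\dots,\psi_m$ be measurable with $\sum_j|\psi_j|^2\le1$. If $v_{ij}=u_i\psi_j\in X$ for all $i,j$, then for $\lambda>0$
$$
N(T-\lambda V)\ge\sum_{i,j}\big(\|v_{ij}\|_V^2-\lambda^{-1}q[v_{ij}]\big).
$$
\end{lemma}

\begin{proof}
Bessel's inequality gives $\sum_{i,j}|(g,v_{ij})_V|^2\le\sum_j\|g\bar\psi_j\|_V^2\le\|g\|_V^2$. By duality, $v_z=\sum z_{ij}v_{ij}$ satisfies $\|v_z\|_V\le|z|$ for $z\in\mathbb C^{km}$. Hence the Hermitian form $z\mapsto\|v_z\|_V^2-\lambda^{-1}q[v_z]$ has all its eigenvalues at most $1$. The number of its positive eigenvalues is thus at least its trace. Finally, $z\mapsto v_z$ is injective on the positive spectral subspace.
\end{proof}

We consider two conditions on a function $0\le U\in L^1_{loc}$.
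\begin{itemize}
\item[(H)] $\int U|u|^2\le a\,h[u]$ for all $u\in X$.
\item[(L)] For every compactly supported Lipschitz function $r\ge0$ there are $w_1,w_2,\ldots\in X$ with $\sum_j|w_j|^2\ge r^2$ a.e.\ and $\sum_jh[w_j]\le b\,E_U[r]$.
\end{itemize}

\begin{proposition}\label{compare}
Condition {\rm(H)} implies
$$N(H_B-V)\le2N(-\Delta+U-2(2+a)V).$$
Condition {\rm(L)} implies
$$N(-\Delta+U-V)\le2N(H_B-16(1+b)V).$$
\end{proposition}

\begin{proof}
Assume (H) and let $N(H_B-V)\ge k$. Choose $u_1,\dots,u_k\in C_0^\infty$, orthonormal in $L^2(Vdx)$, with $h[u_i]<1$. Write $u=(u_1,\dots,u_k)$ and $r=|u|$. Put $\psi=u/r$ where $r>0$ and $\psi=0$ elsewhere. The matrix function $v=u\otimes\bar\psi$ is Lipschitz, $|v|=r$, and $\nabla v=0$ a.e.\ on $\{r=0\}$.

On $\{r>0\}$ write $D_l\psi=i\alpha\psi+\xi$ with $\xi\perp\psi$, for $l=1,2$. Here $\alpha$ is real because $|\psi|=1$. The vector potential cancels in the derivative of $\psi\otimes\bar\psi$, and so does $\alpha$:
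$$
\partial_lv=(\partial_lr)\,\psi\otimes\bar\psi+r\,\xi\otimes\bar\psi+r\,\psi\otimes\bar\xi .
$$
The three terms are orthogonal, so $|\partial_lv|^2=|\partial_lr|^2+2r^2|\xi|^2\le2|D_lu|^2$. Hence $\sum\|v_{ij}\|_V^2=k$ and $\sum E_U[v_{ij}]\le(2+a)k$. Lemma \ref{bessel} with $\lambda=2(2+a)$ gives the first claim.

Assume (L) and let $N(-\Delta+U-V)\ge k$. Choose $f_1,\dots,f_k\in C_0^\infty$, orthonormal in $L^2(Vdx)$, with $E_U[f_i]<1$. Apply (L) to $r=|f|$, noting that $E_U[r]\le k$. Put
$$
w=(w_1,\dots,w_m),\qquad\omega=\max\{r,|w|,1/m\},\qquad v=f\otimes w/\omega .
$$
Since $r,|w|\le\omega$, we have $|Dv|\le|\nabla f|+|Dw|+|\nabla\omega|\le2|\nabla f|+2|Dw|$. So $\sum h[v_{ij}]\le8(1+b)k$. As $m\to\infty$, dominated convergence gives $\sum\|v_{ij}\|_V^2=\int Vr^2|w|^2\omega^{-2}\to k$. Lemma \ref{bessel} with $\lambda=16(1+b)$ gives the second claim.
\end{proof}

The next statement is proved in Section \ref{sec-hardy}.

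\begin{proposition}\label{key}
The function $W_B$ is locally integrable and satisfies {\rm(H)} and {\rm(L)} with absolute constants $a$ and $b$. If $B\ne0$, then $\beta_Q>0$ for some $Q$.
\end{proposition}

In the rest of this section $E=E_{W_B}$.

\subsection{Proof of Theorem \ref{main}}
Combine Propositions \ref{compare} and \ref{key}. For the last assertion take $U=0$ and $a=0$. \qed

\subsection{Proof of Theorem \ref{cond}}
We use the following result of J{\o}rgensen and Lang \cite[Thm.~2 and Prop.~1]{jl}, which builds on work of Fujiwara and Papasoglu.

\smallskip
\emph{There is an absolute constant $c_0$ with this property. For every $s>0$, every geodesic metric space that admits a continuous injection into $\R^2$ is covered by three families of sets of diameter at most $c_0s$, such that distinct sets of the same family are at distance at least $s$.}
\smallskip

Test functions with disjoint supports give $N(-\Delta+W_B-V)\ge\mathcal C_B(V)$. By Theorem \ref{main} it remains to show that $N(-\Delta+W_B-V)\ge k\ge1$ implies $\mathcal C_B(CV)\ge ck$.

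Choose $f=(f_1,\dots,f_k)$ and $r=|f|$ as in the proof of Proposition \ref{compare}. The measure $m=Vr^2dx$ has mass $k$. Fix $\delta>0$ with $m(\{r<\delta\})\le k/4$ and $\delta^2|\operatorname{supp}f|\le k$. Let $d$ be the distance of the complete Riemannian metric $\rho^2|dx|^2$, where
$$
\rho^2=\frac{|\nabla f|^2+\delta^2}{r^2+\delta^2}.
$$
Along a curve of unit speed for this metric we have $|f'|\le r+\delta$. Therefore
$$|f(y)-f(x)|\le(e^{d(x,y)}-1)(r(x)+\delta).$$
If $r(x)\ge\delta$ and $d(x,y)\le1/5$, the right side is at most $r(x)/2$. The unit vector $z=f(x)/r(x)$ then satisfies $|f(y)\cdot\bar z|\ge r(y)/3$. Since $\|f\cdot\bar z\|_V=1$, every closed subset of $\{r\ge\delta\}$ of diameter at most $1/5$ has $m$-measure at most $9$.

Take the three families with $s=1/(5c_0)$, and intersect the closures of their members with the compact set $\{r\ge\delta\}$. Each family becomes finite, and one of them has total measure at least $k/4$. Group its members greedily into unions $K^1,\dots,K^n$ with $1/4\le m(K^i)<37/4$, leaving over a measure less than $1/4$. Then $n\ge1$, and hence $n\ge k/38$.

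The Lipschitz functions $g_i=r\,(1-3d(\cdot,K^i)/s)_+$ have disjoint supports, and $\|g_i\|_V^2\ge1/4$. Since $r^2\rho^2\le|\nabla f|^2+\delta^2$, we have $\sum_iE[g_i]\le Ck\le Cn$. So at least half of the $g_i$ satisfy $E[g_i]\le C\|g_i\|_V^2$. For such a function $g$, \eqref{trunc} gives
$$
\sum_l4^lE[\theta_l(g)]\le6E[g]\le C\sum_l4^l\int_{\{g\ge2^l\}}V .
$$
Thus for some $l$ the sets $K=\{g\ge2^l\}$ and $\Omega=\{g>0\}$ satisfy $\capa_B(K,\Omega)<2C\int_KV$. These sets $\Omega$ are disjoint. \qed

\subsection{Proof of Theorem \ref{clr}}
We may assume that the integral is finite. For a.e.\ $x$ with $V(x)>0$ choose measurably a square $Q=Q(x)$ that attains the infimum $G(x,V(x))$ within a factor $2$. Let $S=S(x)$ be the largest dyadic square containing $x$ with $\ell_S\le\ell_Q$ and $|S|V(x)\le\eta$. For a small absolute constant $\eta$, \eqref{max} and the maximal theorem give
\begin{equation}\label{high}
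\int V(x)|f(x)-\av f_{S(x)}|^2dx\le\tfrac14E[f],\qquad f\in C_0^\infty .
\end{equation}

Let $L=\ell_Q+\dist(x,Q)$. The Fourier transform of $\id_S/|S|-\id_Q/|Q|$ is bounded by $C\min\{L|\xi|,1,(\ell_S|\xi|)^{-1}\}$. By Plancherel's theorem,
$$|\av f_S-\av f_Q|^2\le C(1+\log(L/\ell_S))\|\nabla f\|_2^2.$$
Condition (L) with $r=|f|$ gives $b_Q|\av f_Q|^2\le CE[f]$. Since $\log(\ell_Q/\ell_S)\le C+\log(1+V(x)|Q|)$, we obtain
\begin{equation}\label{low}
|\av f_{S(x)}|^2\le C\,G(x,V(x))\,E[f].
\end{equation}

Let $f_1,\dots,f_k$ be an $E$-orthonormal basis of a subspace on which $E[f]<\|f\|_V^2$ for $f\neq0$. By \eqref{high}, $\int V|\av{f_j}_{S(x)}|^2dx\ge1/4$ for each $j$. By \eqref{low} and Bessel's inequality, $\sum_j|\av{f_j}_{S(x)}|^2\le CG(x,V(x))$. Hence $N(-\Delta+W_B-V)\le C\int VG(x,V)\,dx$. Now apply Theorem \ref{main} and note that $G(x,Cv)\le(1+\log C)G(x,v)$ for $C\ge1$. \qed

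\subsection{Proof of Corollary \ref{end}}
For \eqref{e1}, take $b_Q=\beta_Q$ and use one fixed square with $\beta_Q>0$ in the infimum defining $G$.

If \eqref{lwh} holds, we may take for $b_F$, $F\in\F$, a positive number independent of $F$. Then $G(x,v)\le C_B(1+\log(1+(1+|x|^2)v))$. Let $Z$ be the domain of integration in \eqref{e2}. By \eqref{lwh}, $N(H_B-V)\le N(H_B-2V\id_Z)$. On $Z$ the logarithm is bounded from below, so \eqref{e2} follows. \qed

\section{\bf Hardy inequalities}\label{sec-hardy}

In this section we prove Proposition \ref{key}. Condition (H) is a Hardy inequality, and (L) expresses its optimality.

\subsection{A dyadic model}
Fix $\varphi\in C_0^\infty((-1,1)^2)$ with $0\le\varphi\le1$ and $\varphi=1$ on $[-\frac12,\frac12]^2$. Let $\varphi_S$ be its translate and dilate with $\id_S\le\varphi_S\le\id_{2S}$.

\begin{lemma}\label{synth}
{\rm(a)} For finite sums,
$$\Big\|\nabla\sum_Sa_S\varphi_S\Big\|_2^2\le C\sum|a_S|^2,\qquad \Big\|\sum_{S\subset Q}a_S\varphi_S\Big\|_2^2\le C|Q|\sum|a_S|^2.$$

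{\rm(b)} For $g\in H^1(Q)$ there are $a_S\ge0$ with $|g|\le\sum_{S\subset Q}a_S\id_S$ a.e.\ on $Q$ and
$$\sum a_S^2\le C\Big(\int_Q|\nabla g|^2+\av{|g|^2}_Q\Big).$$
\end{lemma}

\begin{proof}
(a) Let $g_n$ and $\alpha_n^2$ be the parts of $\sum a_S\varphi_S$ and $\sum|a_S|^2$ with $\ell_S=2^{-n}$. Then $\|g_n\|_2\le C2^{-n}\alpha_n$ and $\|\Delta g_n\|_2\le C2^n\alpha_n$. Integration by parts gives $|(\nabla g_m,\nabla g_n)|\le C2^{-|m-n|}\alpha_m\alpha_n$. Both estimates follow by summation.

(b) Scale to $\ell_Q=1$ and extend $g$ to $H^1(\R^2)$. Write $g=\sum_{n\ge0}g_n$, where $\hat g_0$ is the restriction of $\hat g$ to $|\xi|<1$ and $\hat g_n$, $n\ge1$, its restriction to $2^{n-1}\le|\xi|<2^n$. For $\ell_S=2^{-n}$ put $a_S=\sup_S|g_n|$. Sobolev's inequality gives $a_S^2\le C\int_S(4^n|g_n|^2+4^{-n}|\nabla^2g_n|^2)$. Hence $\sum a_S^2\le C\sum4^n\|g_n\|_2^2\le C\|g\|_{H^1}^2$.
\end{proof}

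For measurable $\nu:\R^2\to[0,\infty]$ define, with $0\cdot\infty=0$,
$$
\gamma_Q(\nu)=\inf_{a_S\ge0}\bigg\{\sum_{S\subset Q}a_S^2+\int_Q\Big(1-\sum_{S\subset Q}a_S\id_S\Big)_+^2\nu\,dx\bigg\}\in[0,1].
$$
For a measurable set $K$ put $\kappa_Q(K)=\gamma_Q(\infty\cdot\id_K)$. This dyadic capacity is monotone in $K$.

\begin{lemma}\label{tree}
{\rm(a)} Let $s_Q$ be the sum of $\gamma_S$ over the four children $S$ of $Q$. Then $\gamma_Q=s_Q/(1+s_Q)$, and
$$
\gamma_Q^2\le s_Q-\gamma_Q\le5\gamma_Q^2,\qquad\sum_Q\gamma_Q(\nu)^2\le\int_{\R^2}\nu .
$$

{\rm(b)} If $t>\gamma_Q(\nu)$, there is $\chi\in X$ with $0\le\chi\le\id_{2Q}$ and
$$
\|\nabla\chi\|_2^2+|Q|^{-1}\|\chi\|_2^2+\int_Q(1-\chi)^2\nu\le Ct .
$$
In particular, $|K\cap Q|\le C|Q|\,\kappa_Q(K)$.

{\rm(c)} If $g\in H^1(Q)$, then $\kappa_Q(\{|g|\ge1\})\le C(\int_Q|\nabla g|^2+\av{|g|^2}_Q)$.
\end{lemma}

\begin{proof}
Fixing $a_Q=a$ and rescaling the other coefficients gives $\gamma_Q=\min_{0\le a\le1}(a^2+(1-a)^2s_Q)=s_Q/(1+s_Q)$. Thus $s_Q-\gamma_Q=(1+s_Q)\gamma_Q^2$, where $s_Q\le4$. Sum this over the first $n$ generations of squares in $Q$. The left side telescopes, and $\gamma_S\le\int_S\nu$. This gives $\sum_{S\subset Q}\gamma_S^2\le\int_Q\nu$, and (a) follows.

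For (b) take $\chi=\min\{1,\sum a_S\varphi_S\}$ with nearly optimal $a_S$ and use Lemma \ref{synth}(a). Part (c) follows from Lemma \ref{synth}(b).
\end{proof}

\subsection{Proof of (H)}
Let first $v\in X$ satisfy $|v|\le1$. Call $P$ \emph{heavy} if $|v|=1$ on at least half of $P$. We claim that
\begin{equation}\label{heavy}
\sum_{P\text{ heavy}}\beta_P^2\le C\,h[v].
\end{equation}
Put $\nu=|Dv|^2$, and let $T_P$ be the sum of $\gamma_S(\nu)$ over the nine squares $S$ of side $\ell_P$ forming $3P$. Let $t>T_P$. The maximum $\chi$ of the nine functions from Lemma \ref{tree}(b) satisfies
$$
\int_{3P}|D((1-\chi)v)|^2\le2\|\nabla\chi\|_2^2+2\int_{3P}(1-\chi)^2\nu\le Ct,\qquad\|\chi\|_2^2\le Ct|P|.
$$
If $P$ is heavy and $t\le c$, then $\int_P|(1-\chi)v|^2\ge|P|/4$, so that $\beta_P\le Ct$. If $t>c$, the same bound follows from $\beta_P\le1$. Hence $\beta_P\le CT_P$ for heavy $P$, and Lemma \ref{tree}(a) gives \eqref{heavy}.

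Now let $u\in X$ and $f=|u|$, and let $m_P$ be a median of $f$ on $P$. Then
\begin{equation}\label{split}
\int W_Bf^2=\sum_P\beta_P^2\av{f^2}_P\le4\sum_P\beta_P^2m_P^2+\sum_P\frac1{|P|}\int_{P\cap\{f>2m_P\}}f^2 .
\end{equation}
Put $u_k=\theta_k(f)u/f$. On $\{f>0\}$ we have
$$|Du|^2=|\nabla f|^2+f^2|D(u/f)|^2,\qquad |Du_k|^2=|\nabla\theta_k(f)|^2+\theta_k(f)^2|D(u/f)|^2.$$
So $\sum4^kh[u_k]\le6h[u]$ by \eqref{trunc}. If $2^k\le m_P<2^{k+1}$, then $P$ is heavy for $u_k$. By \eqref{heavy}, the first sum on the right of \eqref{split} is at most $Ch[u]$.

For the second sum, note that $|m_P-\av f_P|\le2\av{|f-\av f_P|}_P$. If $x\in P$ and $f(x)>2m_P$, then \eqref{max} gives
$$f(x)\le2|f(x)-m_P|\le C\ell_P\,\mathsf M|\nabla f|(x).$$
For fixed $x$, the sum of $f(x)^2/\ell_P^2$ over these squares is therefore dominated by a geometric series with sum $C(\mathsf M|\nabla f|(x))^2$. So the second sum is at most $C\|\nabla f\|_2^2\le Ch[u]$. This proves (H), and with it $W_B\in L^1_{loc}$. \qed

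\subsection{Proof of (L)}
For a bounded measurable set $K$ put
$$
\Gamma(K)=\sum_P\min\{\beta_P,\kappa_P(K)\}^2 .
$$

\begin{lemma}\label{gam}
If $f\in X$, $0\le f\le1$ and $f=1$ on $K$, then $\Gamma(K)\le CE_{W_B}[f]$.
\end{lemma}

\begin{proof}
The squares with $\av f_P\ge1/2$ contribute at most $4\sum\beta_P^2\av{f^2}_P=4\int W_Bf^2$. By Lemma \ref{tree}(a) it suffices to show that $\kappa_P(K)\le C\gamma_P(|\nabla f|^2)$ when $\av f_P<1/2$.

Let $t>\gamma_P(|\nabla f|^2)$. Since $\kappa_P\le1$, we may assume that $t$ is small. Take $\chi$ from Lemma \ref{tree}(b) and put $g=(1-\chi)(1-f)$. Then $\int_P|\nabla g|^2\le Ct$ and $\av g_P\ge\frac12-C\sqrt t\ge\frac14$. The function $1-g/\av g_P$ equals $1$ on $K$ and has mean zero on $P$. Poincar\'e's inequality and Lemma \ref{tree}(c) give $\kappa_P(K)\le Ct$.
\end{proof}

We shall use one more consequence of the diamagnetic and Poincar\'e inequalities. If $\av{|\psi|^2}_{3S}=1$ and $m=\av{|\psi|}_{3S}\le1$, then
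\begin{equation}\label{flat}
\av{(1-|\psi|)^2}_{3S}=2(1-m)\le2(1-m^2)\le C\int_{3S}|D\psi|^2 .
\end{equation}

\begin{lemma}\label{step}
There is an absolute constant $\eps\in(0,1)$ with the following property. Suppose that $\kappa=\kappa_S(Y)>0$ and $\beta_S\le\eps\kappa$. Then there are $u\in X$ and $Y_S\subset Y\cap S$ such that
$$
|u|=1\ \text{a.e.\ on }(Y\cap S)\setminus Y_S,\qquad h[u]\le C\kappa,\qquad\kappa_S(Y_S)\le\kappa/2 .
$$
\end{lemma}

\begin{proof}
By \eqref{defW} there is $\psi\in X$ with $\av{|\psi|^2}_{3S}=1$ and $\int_{3S}|D\psi|^2\le18\eps\kappa$. Put $Y_S=Y\cap S\cap\{|\psi|<1/2\}$. Lemma \ref{tree}(c) with $g=2(1-|\psi|)$, together with \eqref{flat}, gives $\kappa_S(Y_S)\le C\eps\kappa$. We fix $\eps$ so that $C\eps\le1/2$.

Take $\chi$ from Lemma \ref{tree}(b) with $\nu=\infty\cdot\id_Y$ and $t=2\kappa$. Then $\chi=1$ a.e.\ on $Y\cap S$. The function $u=\chi\psi/\max\{|\psi|,1/2\}$ satisfies $|Du|\le|\nabla\chi|+4|D\psi|\id_{3S}$, and has the required properties.
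\end{proof}

\begin{lemma}\label{cover}
If $\Gamma(K)<\infty$ and $\delta>0$, there are $u_1,u_2,\ldots\in X$ with $\sum|u_j|^2\ge1$ a.e.\ on $K$ and $\sum h[u_j]\le C\Gamma(K)+\delta$.
\end{lemma}

\begin{proof}
Consider a pair $(Q,Y)$ with $Y\subset K\cap Q$. Its \emph{stopping squares} are the maximal $S\subset Q$ with $\kappa_S(Y)>0$ and $\beta_S\le\eps\kappa_S(Y)$. They cover $Y$ up to a null set. Indeed, as $S$ shrinks to a density point of $Y$, the capacity $\kappa_S(Y)$ stays bounded below by Lemma \ref{tree}(b), while $\beta_S\le\int_{3S}|A|^2\to0$.

Let $\mathcal P(Q,Y)$ consist of the squares $P\subset Q$ that lie in no stopping square. They satisfy $\kappa_P(Y)\le\eps^{-1}\min\{\beta_P,\kappa_P(K)\}$. Each child of such a square is either a stopping square or a member of $\mathcal P(Q,Y)$. Summing the inequality $s_P-\gamma_P\le5\gamma_P^2$ over $\mathcal P(Q,Y)$, generation by generation, we get
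\begin{equation}\label{tel}
\sum_{S\text{ stopping}}\kappa_S(Y)\le\kappa_Q(Y)+5\eps^{-2}\sum_{P\in\mathcal P(Q,Y)}\min\{\beta_P,\kappa_P(K)\}^2 .
\end{equation}
Apply Lemma \ref{step} to every stopping square $S$. We keep the function $u$, and call $(S,Y_S)$ a successor of $(Q,Y)$.

Start with the pairs $(Q,K\cap Q)$, where $Q$ runs over four dyadic squares of side $\ell$ that have a vertex at the origin and cover $K$. Then pass to successors indefinitely. Let $y_n$ be the sum of $\kappa_Q(Y)$ over the pairs of the $n$-th stage, and $x_n$ the sum of the left sides of \eqref{tel} over these pairs. By the recursion in Lemma \ref{tree}(a), $y_0\to0$ as $\ell\to\infty$.

The families $\mathcal P(Q,Y)$ of different pairs are disjoint, and $y_{n+1}\le x_n/2$. Hence \eqref{tel} gives
$$
\sum_nx_n\le2y_0+10\eps^{-2}\Gamma(K).
$$
The functions we have kept have total energy at most $C\sum x_n$, which is the required bound when $\ell$ is large. Almost every point of $K$ at which none of them has modulus $1$ lies in one of the sets $Y$ of each stage. The union of the sets $Y$ of stage $n$ has measure at most $C\ell^2y_n$, and this tends to zero.
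\end{proof}

Now let $r\ge0$ be Lipschitz with compact support. By Lemmas \ref{gam} and \ref{cover}, for each $k\in\Z$ there are $u_{k,j}\in X$ with $\sum_j|u_{k,j}|^2\ge1$ a.e.\ on $\{r\ge2^k\}$ and $\sum_jh[u_{k,j}]\le CE_{W_B}[\theta_k(r)]$. By \eqref{trunc}, the functions $2^{k+1}u_{k,j}$ satisfy (L). \qed

\subsection{Non-zero fields}
Suppose that $\beta_Q=0$, and take $\psi_n$ with $\av{|\psi_n|^2}_{3Q}=1$ and $\int_{3Q}|D\psi_n|^2\to0$. The functions $\psi_n/\max\{|\psi_n|,1\}$ are bounded in $H^1(3Q)$. By \eqref{flat}, a weak limit point $\psi$ satisfies $|\psi|=1$ and $\nabla\psi=iA\psi$. Hence $A=\operatorname{Im}(\bar\psi\nabla\psi)$ and $B=2\operatorname{Im}(\overline{\partial_1\psi}\,\partial_2\psi)=0$ inside $3Q$. So $\beta_Q>0$ for some $Q$ unless $B=0$. This completes the proof of Proposition \ref{key}. \qed

\section{\bf Proofs of the main results: strong coupling}

Let $U_0=\id_{\{|x|<1\}}$ and $U_1=(1+|x|^2)^{-1}$. We define $M_\sigma(-\Delta+U)$ in the same way as $M_\sigma(H_B)$, and first treat these two scalar operators. In this section constants may depend on $\sigma$.

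\begin{lemma}\label{U1}
$M_\sigma(-\Delta+U_1)\simeq[V]_\sigma$.
\end{lemma}

\begin{proof}
Write $\mu=Vdx$. For a frame $R=Q\setminus Q'$ put
$$\tau'(R)=\mu(R)^{-1}\sum_{S\subset Q}\mu(S\cap R)^2,$$
with $\tau'(R)=0$ if $\mu(R)=0$. The terms of the sum with $\ell_S=2^{-n}\ell_Q$ add up, within a factor $25$, to the $\mu\times\mu$-measure of $\{(x,y)\in R^2:|x-y|\le2^{1/2-n}\ell_Q\}$. Summing over $n\ge0$ gives $\tau'\simeq\tau$, so we may work with $\tau'$.

\smallskip
\emph{Upper bound.} Let $t$ be a small absolute constant, to be fixed below. Call a frame \emph{bad} if $\tau'>t$, and suppose that the maximal number $n$ of disjoint bad frames is finite. By homogeneity it suffices to show that $N(-\Delta+U_1-V)\le28n$.

Take disjoint bad frames $R_j=Q_j\setminus Q_j'$, $j\le n$. If $P\cap R_j$ is bad for some $P\subsetneq Q_j$, replace $R_j$ by it. This process stops. Otherwise there would be a strictly decreasing sequence of bad squares $P_i$. By monotone convergence, $P_i\setminus P_l$ is bad for $l$ large, and we would obtain infinitely many disjoint bad frames.

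Call a frame $\Pi$ with outer square $Q$ \emph{regular} if $P\cap\Pi$ is not bad for any $P\subset Q$. Each $R_j$ is now the union of at most four regular frames. Any frame disjoint from all the $R_j$ is regular, because $n$ is maximal.

Let $\F'$ consist of the members of $\F$ that contain some $R_j$. Take the squares of $\F'$, the $Q_j$ and the non-empty $Q_j'$, and add the smallest common dyadic ancestor of any two that lie in the same member of $\F$. This gives a family $\mathcal A$ of at most $6n$ squares, closed under that operation. A child $P$ of a member of $\mathcal A$ contains at most one maximal member $P'$ of $\mathcal A$; put $P'=\emptyset$ if it contains none. The sets $P\setminus P'$ partition $\bigcup\F'$, and each of them is either contained in some $R_j$ or disjoint from all of them. Hence $\bigcup\F'$ is a disjoint union of at most $28n$ regular frames. The squares of $\F\setminus\F'$ are regular too.

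Let $\Pi=Q\setminus Q'$ be regular and let $m$ be the restriction of $\mu$ to $\Pi$. Then $\sum_{S\subset P}m(S)^2\le t\,m(P)$ for all $P\subset Q$. By the dyadic Carleson embedding theorem, this condition implies $\sum_{S\subset Q}|\int_Sg\,dm|^2\le4t\int|g|^2dm$. By duality, $\int(\sum a_S\id_S)^2dm\le4t\sum a_S^2$. So Lemma \ref{synth}(b) gives
\begin{equation}\label{emb}
\int_\Pi V|g|^2\le Ct\Big(\int_Q|\nabla g|^2+\av{|g|^2}_Q\Big),\qquad g\in H^1(Q).
\end{equation}

If $Q'\neq\emptyset$, the interior of $(3Q'\cap Q)\setminus Q'$ is a connected Lipschitz domain with one of three shapes, up to similarity. Hence there is a linear extension $f\mapsto\tilde f$ from $\Pi$ to $Q$ with $\int_Q|\nabla\tilde f|^2\le C\int_\Pi|\nabla f|^2$. Under the single linear condition $\av{\tilde f}_Q=0$, inequality \eqref{emb} and Poincar\'e's inequality give $\int_\Pi V|f|^2\le Ct\int_\Pi|\nabla f|^2$.

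For $F\in\F\setminus\F'$ we use \eqref{emb} directly, with $|F|^{-1}\le CU_1$ on $F$. Altogether, $\|f\|_V^2\le CtE_{U_1}[f]$ on a subspace of codimension at most $28n$. It remains to choose $t=1/C$.

\smallskip
\emph{Lower bound.} Let $M=M_\sigma(-\Delta+U_1)$, let $t>0$, and let $R_j=Q_j\setminus Q_j'$, $j\le n$, be disjoint frames with $\tau'>t$. Choose finite families $\mathcal S_j$ of squares $S\subset Q_j$, $S\not\subset Q_j'$, with
$$\alpha_j^2:=\sum_{S\in\mathcal S_j}\mu(S\cap R_j)^2>t\mu(R_j).$$
The families are disjoint, since $|S\cap R_j|\ge\frac34|S|$ for $S\in\mathcal S_j$. Put
$$
\phi_j=\alpha_j^{-1}\sum_{S\in\mathcal S_j}\mu(S\cap R_j)\varphi_S,\qquad g_j=\mu(R_j)^{-1/2}\id_{R_j}.
$$
Lemma \ref{synth}(a) and the properties of $\F$ give $E_{U_1}[\sum z_j\phi_j]\le C|z|^2$ for $z\in\mathbb C^n$. The $g_j$ are orthonormal in $L^2(\mu)$, and $(\phi_j,g_j)_V>\sqrt t$. Hence the singular values $s_1\ge\dots\ge s_n$ of the map $\mathbb C^n\ni z\mapsto\sum z_j\phi_j\in L^2(\mu)$ satisfy $\sum s_j\ge n\sqrt t$.

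If $s_j>0$, the first $j$ singular vectors show that $N(-\Delta+U_1-2Cs_j^{-2}V)\ge j$. Thus $s_j\le C(M/j)^{1/(2\sigma)}$. Summing over $j$ gives $n\sqrt t\le CM^{1/(2\sigma)}n^{1-1/(2\sigma)}$, that is, $t^\sigma n\le CM$.
\end{proof}

From now on $\eta$ is a smooth radial function with $0\le\eta\le1$, $\eta=0$ for $|x|\le e$ and $\eta=1$ for $|x|\ge3$.

\begin{lemma}\label{U0}
$M_\sigma(-\Delta+U_0)\simeq[V]_\sigma+\{V\}_\sigma$.
\end{lemma}

\begin{proof}
Let $I_n=[2^{n-1},2^n)$ and let $m$ be the image of $Vdx$ under $s=\log|x|$, so that $\zeta_n=2^nm(I_n)$.

Since $U_0\le2U_1$, Lemma \ref{U1} gives $M_\sigma(-\Delta+U_0)\ge c[V]_\sigma$. Let $f_n$ be the piecewise linear function of $s$ that equals $1$ on $I_n$ and vanishes outside $[2^{n-2},2^{n+1}]$. Then $E_{U_0}[f_n]\le C2^{-n}$ and $\|f_n\|_V^2\ge2^{-n}\zeta_n$. Functions whose indices are congruent modulo $3$ do not overlap. Therefore $N(-\Delta+U_0-C\lambda V)\ge\frac13\#\{n:\lambda\zeta_n>1\}$, which completes the lower bound.

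For the upper bound let $f_0$ be the angular mean of $f\in C_0^\infty$, and put $y(s)=(\eta f_0)(e^s)$. We have $\int|x|^{-2}|f-f_0|^2\le\|\nabla f\|_2^2$ and $\int_{|x|<3}|f|^2\le CE_{U_0}[f]$. With the one-dimensional Hardy inequality this gives
$$
E_{U_1}[f-\eta f_0]+\int_1^\infty\big(|y'|^2+s^{-2}|y|^2\big)ds\le CE_{U_0}[f].
$$
In particular, $\|f-\eta f_0\|_V^2\le\frac14E_{U_0}[f]$ on a subspace of codimension at most $N(-\Delta+U_1-CV)\le C[V]_\sigma$.

It remains to estimate $\|\eta f_0\|_V^2=\int|y|^2dm$. Let $t$ be a small absolute constant. If $\zeta_n\le t$, then
$$
\int_{I_n}|y|^2dm\le2^{-n}t\sup_{I_n}|y|^2\le Ct\int_{I_n}\big(|y'|^2+s^{-2}|y|^2\big)ds .
$$
If $\zeta_n>t$, let $k=\lceil\sqrt{\zeta_n/t}\,\rceil$. Cut $I_n$ into $k$ parts of equal length, and also into $k$ parts of equal measure. This gives at most $2k$ intervals $J$, each with $|J|m(J)\le t$. If $y$ vanishes at their left endpoints, then $\int_{I_n}|y|^2dm\le t\int_{I_n}|y'|^2$.

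Thus $\|\eta f_0\|_V^2\le\frac14E_{U_0}[f]$ under at most $C\sum_{\zeta_n>t}\sqrt{\zeta_n}\le C\{V\}_\sigma$ further linear conditions. Hence $N(-\Delta+U_0-V)\le C([V]_\sigma+\{V\}_\sigma)$, and homogeneity concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
By Proposition \ref{compare} and Lemmas \ref{U1} and \ref{U0}, we only have to check (H) and (L) for $U_0$ and $U_1$, with constants depending on $B$.

If $B\ne0$, then $\beta_Q>0$ for some $Q$, and $\av{|u|^2}_Q\le h[u]/\beta_Q$. Poincar\'e's inequality for $|u|$ then gives $\int_{|x|<\varrho}|u|^2\le C_{B,\varrho}h[u]$ for every $\varrho$. So $U_0$ satisfies (H), which proves (i). Hypothesis \eqref{lwh} is (H) for $U_1$, which proves (ii).

Under Assumption \ref{ass} we choose the gauge $A=\frac1{2\pi}\frac{x^\perp}{|x|^2}*B$. By the Hardy--Littlewood--Sobolev inequality, $A\in L^q_{loc}$ for some $q>2$. Splitting the convolution at $|y|=|x|/2$ gives, in polar coordinates $(|x|,\vartheta)$,
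\begin{equation}\label{asym}
A=\Phi\nabla\vartheta+O(|x|^{-1-\delta'})\quad\text{at infinity},\qquad0<\delta'<\min\{\delta,1\}.
\end{equation}
The H\"older and Sobolev inequalities now give $h[r]=\int(|\nabla r|^2+|A|^2r^2)\le C_BE_{U_1}[r]$ for real $r$. So $U_1$ satisfies (L), with $w_1=r$.

Let $\Phi\notin\Z$. On the circle $|x|=\varrho$, the tangential part of $H_B$ has lowest eigenvalue $\varrho^{-2}\dist(\Phi_\varrho,\Z)^2$, where $2\pi\Phi_\varrho$ is the circulation of $A$; see \cite{lw}. By \eqref{asym}, $\Phi_\varrho\to\Phi$. Together with the local bound above, this shows that $U_1$ satisfies (H).

Let $\Phi\in\Z$. Put $w_1=\sqrt2(1-\eta)r$ and $w_2=\sqrt2\,\eta\,e^{i\Phi\vartheta}r$. Then $|w_1|^2+|w_2|^2\ge r^2$. By \eqref{asym}, $h[w_1]+h[w_2]\le CE_U[r]$ with some $U\in L^{q/2}_{loc}$ that is $O(|x|^{-2-2\delta'})$ at infinity. The logarithmic Hardy inequality $\int_{|x|>3}r^2(|x|\log|x|)^{-2}\le CE_{U_0}[r]$ and Sobolev's inequality give $E_U[r]\le C_BE_{U_0}[r]$. So $U_0$ satisfies (L), and (iii) is proved. \qed

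\subsection{Proof of Corollary \ref{orl}}
Clearly $\{V\}_1\le\sum\zeta_n\le2\int_{|x|>1}V\log|x|$. Let $R=Q\setminus Q'$ be a frame in $F\in\F$, and suppose that $v=\av V_F>0$. We use the inequality $ab\le a\log(e+a/v)+vbe^b$, valid for $a,b\ge0$, with $a=V(y)$ and $b=\log(2\ell_Q/|x-y|)$. Integration in $y$ gives
$$
\tau(R)\le\int_RV\log(e+V/v)+Cv|R| .
$$
Summing over disjoint frames, we obtain $[V]_1\le C\sum_{F\in\F}\int_FV\log(e+V/\av V_F)$. Now apply parts (i) and (ii) of Theorem \ref{sharp}. \qed

\begin{thebibliography}{99}

\bibitem{ars} N.~Arcozzi, R.~Rochberg, E.~Sawyer, Carleson measures for analytic Besov spaces. \emph{Rev. Mat. Iberoamericana} 18 (2002).

\bibitem{bel} A.~Balinsky, W.~D.~Evans, R.~T.~Lewis, On the number of negative eigenvalues of Schr\"odinger operators with an Aharonov--Bohm magnetic field. \emph{Proc. R. Soc. Lond. A} 457 (2001).

\bibitem{bk} M.~Baur, H.~Kova\v{r}\'{\i}k, Cwikel--Lieb--Rozenblum type estimates for the Pauli and magnetic Schr\"odinger operator in dimension two. arXiv:2505.00428.

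\bibitem{bl} M.~Sh.~Birman, A.~Laptev, The negative discrete spectrum of a two-dimensional Schr\"odinger operator. \emph{Comm. Pure Appl. Math.} 49 (1996).

\bibitem{bhsv} R.-D.~Buhai, Y.~Hua, D.~Steurer, A.~V\'ari-Kakas, Finding colorings in one-sided expanders. arXiv:2508.02825.

\bibitem{fr} R.~L.~Frank, Remarks on eigenvalue estimates and semigroup domination. \emph{Contemp. Math.} 500 (2009).

\bibitem{flr} R.~L.~Frank, A.~Laptev, L.~Read, Weighted CLR type bounds in two dimensions. \emph{Trans. Amer. Math. Soc.} 377 (2024).

\bibitem{hkrv} D.~Hundertmark, P.~Kunstmann, T.~Ried, S.~Vugalter, Cwikel's bound reloaded. \emph{Invent. Math.} 231 (2023).

\bibitem{jl} M.~J{\o}rgensen, U.~Lang, Geodesic spaces of low Nagata dimension. \emph{Ann. Fenn. Math.} 47 (2022); arXiv:2004.10576.

\bibitem{ks} R.~Kerman, E.~Sawyer, The trace inequality and eigenvalue estimates for Schr\"odinger operators. \emph{Ann. Inst. Fourier} 36 (1986).

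\bibitem{kms} V.~Kondratiev, V.~Maz'ya, M.~Shubin, Discreteness of spectrum and strict positivity criteria for magnetic Schr\"odinger operators. \emph{Comm. Partial Differential Equations} 29 (2004).

\bibitem{ko} H.~Kova\v{r}\'{\i}k, Eigenvalue bounds for two-dimensional magnetic Schr\"odinger operators. \emph{J. Spectr. Theory} 1 (2011); arXiv:1103.5194.

\bibitem{kr} H.~Kova\v{r}\'{\i}k, P.~C.~Rossaro, Magnetic Hardy inequalities with singular integral weights. arXiv:2602.15665.

\bibitem{ls} A.~Laptev, M.~Solomyak, On spectral estimates for two-dimensional Schr\"odinger operators. arXiv:1201.3074.

\bibitem{lw} A.~Laptev, T.~Weidl, Hardy inequalities for magnetic Dirichlet forms. \emph{Oper. Theory Adv. Appl.} 108 (1999).

\bibitem{lot} J.~R.~Lee, S.~Oveis Gharan, L.~Trevisan, Multiway spectral partitioning and higher-order Cheeger inequalities. \emph{J. ACM} 61 (2014).

\bibitem{ma} V.~Maz'ya, \emph{Sobolev Spaces}. 2nd ed., Springer, 2011.

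\bibitem{po} B.~Poggi, Applications of the landscape function for Schr\"odinger operators with singular potentials and irregular magnetic fields. arXiv:2107.14103.

\bibitem{ro} G.~Rozenblum, Domination of semigroups and estimates for eigenvalues. \emph{St. Petersburg Math. J.} 12 (2001).

\bibitem{sh} E.~Shargorodsky, On negative eigenvalues of two-dimensional Schr\"odinger operators. \emph{Proc. Lond. Math. Soc.} 108 (2014).

\bibitem{shen} Z.~Shen, On bounds of $N(\lambda)$ for a magnetic Schr\"odinger operator. \emph{Duke Math. J.} 94 (1998).

\bibitem{sol} M.~Solomyak, Piecewise-polynomial approximation of functions from $H^\ell((0,1)^d)$, $2\ell=d$, and applications to the spectral theory of the Schr\"odinger operator. \emph{Israel J. Math.} 86 (1994).

\bibitem{we} T.~Weidl, A remark on Hardy type inequalities for critical Schr\"odinger operators with magnetic fields. \emph{Oper. Theory Adv. Appl.} 110 (1999).

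\end{thebibliography}

\end{document}
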